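\documentclass[a4paper,10pt]{article}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\mx}{\mathfrak{m}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\mur}{\mu_{\rr}}
\newcommand{\ii}{\sqrt{-1}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\ord}{ord}

\title{Singularities with unbounded Milnor number\\ and boundedly many real critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study how many real critical points can be split off a real isolated
singularity. We construct a sequence of singularities in a fixed number
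of variables whose Milnor numbers tend to infinity, while the number of
real critical points of their morsifications stays bounded. One bound
serves for all the real forms of these singularities. As a corollary,
Arnold's question on the existence of totally real morsifications has a
negative answer, even if one may change the real form and asks only for
a number of real critical points that tends to infinity with the Milnor
number.
\end{abstract}

\section{Introduction}

A morsification of a holomorphic germ $g\colon(\cc^n,0)\to(\cc,0)$ with
an isolated singularity has $\mu(g)$ critical points, where $\mu(g)$ is
the Milnor number. V.~I.~Arnold asked whether a real germ always has a
real morsification all of whose critical points are real
(\cite{Arn04}, Problem 1975-12). V.~A.~Vassiliev asked, more
demandingly, for one in each component of the complement of the real
discriminant (\cite{Vas15}, \S6).

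In two variables such morsifications underlie the computation of Dynkin
diagrams by N.~A'Campo and S.~M.~Gusein-Zade, who constructed them for
curves with real branches (\cite{ACa75}, \cite{Gus74}). P.~Leviant and
E.~Shustin treated many curves with conjugate branches
(\cite{LevShu18}), and the general case, conjectured there and in
\cite{FPST22}, was recently proved by P.~Portilla Cuadrado
(\cite{Por26}). We know of no published answer in more variables. In
this article we show that in high dimension nothing of the
two-dimensional theorem survives: a large Milnor number does not force
many real critical points.

By a \emph{real form} of a germ we mean a real germ that is right
equivalent to it over $\cc$. Our main result is the following.

\begin{thm}\label{thm:main}
There are a real polynomial $f_0$ in $38$ variables and a constant $C$
such that, for all sufficiently large $N$, the germ $g_N=f_0+x_1^N$ has
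the following properties.
\begin{enumerate}
\item It has an isolated singularity at the origin, and
  $\mu(g_N)\to\infty$ as $N\to\infty$.
\item In any real deformation of any real form of $g_N$, at most $C$
  non-degenerate real critical points split off the origin.
\end{enumerate}
The same holds, with the same $C$, for $g_N+x_{39}^2+\dots+x_n^2$ in any
number $n>38$ of variables.
\end{thm}

The article is organised as follows. First we attach a function of one
variable to any perturbation of a weighted homogeneous polynomial with a
non-real critical orbit. Its critical points give non-real critical
points of the perturbation. Secondly we state a condition under which
these account for all but a controlled part of the Milnor number. We
then construct a polynomial that satisfies the condition. Finally we
pass to a series of isolated singularities in the sense of I.~N.~Iomdin
and L\^e D\~ung Tr\'ang (\cite{Iom74}, \cite{Le80}) and deal with their
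real forms. Obstructing deformations by means of a grading is an idea
that goes back to H.~Pinkham (\cite{Pin74}). The quotient of the ideal
of a critical curve by the Jacobian ideal, to which our condition
refers, is a basic object in the work of R.~Pellikaan and of T.~de~Jong
and D.~van~Straten on non-isolated singularities (\cite{Pel88},
\cite{JonStr90}).

We begin with a classical kind of example, in which the construction
fails. It shows what has to be prevented.

\subsubsection*{Two conjugate lines in the plane}

The critical locus of $f=(x^2+y^2)^2$ consists of two conjugate lines.
For $N\geq5$ the germ $f+x^N$ has Milnor number $2(N-1)+3$: each line
contributes $N-1$, and the remaining branch $y=0$ of the curve
$\partial f/\partial y=0$ contributes $3$. If we only perturb the term
$x^N$, the $2(N-1)$ critical points stay on the two lines, and in
general none of them is real.

Let now $T_N$ be the monic Chebyshev polynomial of degree $N$ and
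consider
\[
  (x^2+y^2-t^2)^2+t^N\,T_N(x/t).
\]
The two lines have become a real circle. The $N-1$ zeros of $T_N'$ lie
in $(-1,1)$, so the circle carries $2(N-1)$ real critical points. For
small $t>0$ there are three more on the axis $y=0$, close to $x=0$ and
$x=\pm t$. Thus all the critical points are real.

The lines were joined by the term $-2t^2(x^2+y^2)$. This polynomial has
lower degree than $f$ and vanishes on the critical locus, but it does not
belong to the Jacobian ideal. We will replace the lines by two conjugate
monomial curves, with weights chosen so that there are too few monomials
in each degree for such a polynomial to exist.

\section{Real deformations and critical values along an orbit}
\label{sec:def}

We write $\oo=\cc\{x_1,\dots,x_n\}$, with maximal ideal $\mx$, and $J_g$
for the Jacobian ideal of $g$. A germ is \emph{real} if its Taylor
coefficients are real. A \emph{real deformation} of a real germ $g$ is a
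real germ $G(x,\lambda)$ with $G(x,0)=g(x)$, considered for real values
of the parameters $\lambda$.

Suppose that $g$ has an isolated singularity, and let $U$ be a small ball
centred at $0$. For small $\lambda$ the function $G(\cdot,\lambda)$ has
$\mu(g)$ critical points in $U$, counted with their Milnor numbers, and
they tend to $0$ with $\lambda$.

\begin{defn}
The \emph{real Milnor number} $\mur(g)$ is the largest integer $m$ for
which some real deformation of $g$ has $m$ non-degenerate critical
points in $U\cap\rr^n$ along a sequence of parameters tending to $0$.
\end{defn}

We will use the versality theorem (\cite{AGV85}, \S8): if the real germs
$1,\varphi_1,\dots,\varphi_m$ span $\oo/J_g$, then every real deformation
of $g$ is induced from $g+\lambda_0+\sum\lambda_i\varphi_i$, up to a real
change of coordinates depending on the parameters. Hence $\mur(g)$ can be
computed in this one deformation, and the constant $\lambda_0$ can be
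omitted.

Fix positive integer weights $w_1,\dots,w_n$ without a common divisor,
and put $s\cdot x=(s^{w_1}x_1,\dots,s^{w_n}x_n)$. Degrees and homogeneity
will refer to these weights. Let $f$ be a real homogeneous polynomial of
degree $D>\max w_i$.

\begin{defn}
An \emph{imaginary node} of $f$ is a critical point $b\in(\cc^*)^n$ at
which the Hessian of $f$ has rank $n-1$, and such that
$\bar b\notin\cc^*\cdot b$.
\end{defn}

Let $b$ be such a point. By Euler's formula $f(b)=0$. The kernel of the
Hessian is spanned by $(w_1b_1,\dots,w_nb_n)$, which is transversal to
the hyperplane $H=\{x_1=b_1\}$. Hence $b$ is a non-degenerate critical
point of $f|_H$. If $V\subset H$ is a sufficiently small ball around $b$,
then
\begin{equation}\label{eq:slice}
  \cc^*\times V\to\cc^n,\quad(s,y)\mapsto s\cdot y,
  \quad\text{is injective, and its image is disjoint from its conjugate.}
\end{equation}
Indeed, $s\cdot y=y'$ with $y,y'\in H$ forces $s^{w_1}=1$, and none of
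these finitely many $s$ fixes $b$ except $s=1$. Likewise
$s\cdot y=\bar y'$ forces $|s|=1$, and the compact set
$\{s\cdot b:|s|=1\}$ does not contain $\bar b$.

By the theorems of Cauchy and Rouch\'e, there are a smaller ball
$V'\subset V$ around $b$ and an $\eta>0$ such that any holomorphic
function $F$ on $V$ with $\sup_V|F-f|<\eta$ has exactly one critical
point in $V'$, and this point is non-degenerate. Given a holomorphic
function $G$, put
\[
  G^s(x)=s^{-D}\,G(s\cdot x).
\]
For those $s\neq0$ for which $G^s$ is defined on $V$ and
$\sup_V|G^s-f|<\eta$, let $y(s)$ be the critical point of $G^s|_{V'}$. It
depends holomorphically on $s$. We call
\[
  u_G(s)=G(s\cdot y(s))=s^D\,G^s(y(s))
\]
the \emph{critical value function} of $G$.

\begin{lem}\label{lem:zeros}
If $u_G'$ has a zero of order $m\geq1$ at $s_0$, then $s_0\cdot y(s_0)$
is a critical point of $G$ with Milnor number $m$. If $G$ is real and
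$u_G'$ has $k$ isolated zeros, then $G$ has at least $2k$ non-real
critical points, both counted with multiplicities.
\end{lem}

\begin{proof}
Near $s_0\cdot y(s_0)$ the Hessian of $G$ with respect to $x_2,\dots,x_n$
is non-degenerate. The equations $\partial_2G=\dots=\partial_nG=0$
therefore define a smooth reduced curve, parametrised by $s\cdot y(s)$.
Along this curve
\[
  u_G'(s)=w_1b_1s^{w_1-1}\,\partial_1G(s\cdot y(s)),
\]
which gives the first statement. By (\ref{eq:slice}), the points so
obtained and their conjugates are all distinct, and this gives the
second.
\end{proof}

We say that a germ $g$ has \emph{principal part} $f$ if $g-f$ contains
only monomials of degree greater than $D$. Then $g^s$ extends
holomorphically to $s=0$ with $g^0=f$, and $u_g$ is holomorphic near
$s=0$. If $g$ has an isolated singularity, $u_g$ is not constant, by the
formula in the last proof. We set
\[
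  \nu(g)=\ord_{s=0}u_g .
\]

\section{Milnor numbers and real Milnor numbers}
\label{sec:bound}

The next proposition is the mechanism behind Theorem~\ref{thm:main}. The
derivative of the critical value function winds $\nu(g)-1$ times along a
circle of fixed radius. We will see that it winds fewer than $D$ times at
the scale of the perturbation, so that it has many zeros in between.

\begin{prop}\label{prop:bound}
Let $b$ be an imaginary node of $f$. Assume the following \emph{rigidity
condition}:
\begin{quote}
$(*)$\quad every real homogeneous polynomial of degree less than $D$ that
vanishes at $b$ belongs to $J_f$.
\end{quote}
Then any real germ $g$ with principal part $f$ and an isolated
singularity satisfies
\[
  \mur(g)\leq\mu(g)-2\nu(g)+2D-2 .
\]
\end{prop}

\begin{proof}
Choose real homogeneous polynomials $\varphi_i$, of degrees $d_i$, whose
classes form a basis of $\bigoplus_{0<d<D}(\rr[x]/J_f)_d$. There is at
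least one, as $x_1$ does not vanish at $b$. Choose also finitely many
monomials $\psi_l$, of degrees $e_l\geq D$, whose classes in $\oo/J_g$
span those of all monomials of degree at least $D$. A homogeneous element
$\sum a_i\partial_if$ of $J_f$, written with homogeneous $a_i$, differs
from $\sum a_i\partial_ig$ by terms of higher degree. By descending
induction on the degree, $1$, the $\varphi_i$ and the $\psi_l$ span
$\oo/J_g$. It is therefore enough to consider
\[
  G=g+\sum_i\lambda_i\varphi_i+\sum_l\lambda'_l\psi_l .
\]

Take a sequence of real parameters $(\lambda,\lambda')\to0$ along which
$G$ has $\mur(g)$ non-degenerate real critical points in $U$. Such points
survive a small change of the parameters, so we may assume that
$\lambda\neq0$. Put
\[
  t=\max_i|\lambda_i|^{1/(D-d_i)} .
\]
Then $t>0$ and $t\to0$. After passing to a subsequence,
$\lambda_it^{d_i-D}$ tends to a real number $c_i$, and $\max|c_i|=1$. We
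have
\begin{equation}\label{eq:Gs}
  G^s=g^s+\sum_i\lambda_is^{d_i-D}\varphi_i+\sum_l\lambda'_ls^{e_l-D}\psi_l,
  \qquad|\lambda_is^{d_i-D}|\leq(t/|s|)^{D-d_i}.
\end{equation}
Hence there are constants $R>1$ and $r>0$ such that, far enough along the
sequence, $u_G$ is defined on the whole annulus $Rt<|s|<2r$. We take $r$
so small that $s\cdot V\subset U$ and $u_g'(s)\neq0$ for $0<|s|<2r$.

Near the circle $|s|=r$ the functions $u_G$ converge uniformly to $u_g$.
So the winding number of $u_G'$ along this circle is eventually
$\nu(g)-1$.

At the other end of the annulus, (\ref{eq:Gs}) shows that $G^t$
converges, uniformly on compact subsets of $\cc^n$, to
\[
  P=f+\sum_ic_i\varphi_i .
\]
Therefore $t^{-D}u_G(t\sigma)=u_{G^t}(\sigma)$ converges to $u_P(\sigma)$
locally uniformly in $|\sigma|>R$. Let $\varphi$ be the non-zero
homogeneous component of $P-f$ of highest degree, and let $d$ be this
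degree, so that $0<d<D$. As $\sigma\to\infty$,
\[
  P^\sigma=f+\sigma^{d-D}\varphi+O(\sigma^{d-D-1}).
\]
The critical point of $P^\sigma|_{V'}$ is $b+O(\sigma^{d-D})$, and the
value of $f$ there is $O(\sigma^{2(d-D)})$. Thus the Laurent expansion of
$u_P$ at infinity is
\[
  u_P(\sigma)=\varphi(b)\,\sigma^d+O(\sigma^{d-1}).
\]
The polynomial $\varphi$ is real and does not belong to $J_f$, so
$\varphi(b)\neq0$ by $(*)$. We can then fix $R'>R$ such that $u_P'$ has
no zero on $|\sigma|=R'$ and has winding number $d-1$ along this circle.
Eventually the same holds for $u_G'$ along $|s|=R't$.

By the argument principle, $u_G'$ has $\nu(g)-d\geq\nu(g)-D+1$ zeros in
$R't<|s|<r$. By Lemma~\ref{lem:zeros}, at least $2(\nu(g)-D+1)$ of the
$\mu(g)$ critical points of $G$ in $U$ are not real.
\end{proof}

\begin{rem}
Vanishing at $b$ imposes two real conditions. So $(*)$ requires
$\rr[x]/J_f$ to have dimension at most $2$ in each degree below $D$. This
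is why we need weights with very few additive relations.
\end{rem}

\section{A polynomial with a rigid imaginary node}
\label{sec:example}

From now on $n=38$. Let $\mm$ be the set of the forty monomials
\begin{gather*}
  p_1=x_1^{17}x_2^2,\qquad p_2=x_2^{17}x_1^2x_3^2,\qquad
  p_i=x_i^{17}x_{i+1}^2\quad(3\leq i\leq37),\qquad p_{38}=x_{38}^{17},\\
  q_1=x_1x_3\cdots x_{37},\qquad q_2=x_2x_4\cdots x_{38}.
\end{gather*}
Put $j(1)=2$ and $j(i)=i-1$ for $i\geq2$. Put $c(i)=1$ for odd $i$ and
$c(i)=2$ for even $i$. The variable $x_i$ occurs exactly in the three
monomials of
\[
  \mm_i=\{p_i,\;p_{j(i)},\;q_{c(i)}\},
\]
with exponents $17$, $2$ and $1$ respectively. The triples $\mm_i$ are
pairwise distinct.

We write $[M]\in\zz^n$ for the exponent vector of a monomial $M$. The
matrix of the $[p_i]$ is block triangular, with determinant
$(17^2-2^2)\,17^{36}$, so these vectors are a basis of $\qq^n$. As $j$
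reverses parity, we have
\begin{equation}\label{eq:rel}
  \sum_{i\text{ odd}}[p_i]=17[q_1]+2[q_2],\qquad
  \sum_{i\text{ even}}[p_i]=2[q_1]+17[q_2].
\end{equation}
Every linear relation among the forty vectors is a combination of these
two. In particular, a non-trivial relation has at least $19$ non-zero
coefficients. Looking at the coefficients of $[p_1]$ and $[p_2]$, we see
that an integral relation is an integral combination of the two.

Let $\omega\in\qq^n$ be defined by $\langle\omega,[p_i]\rangle=1$ for all
$i$, that is,
\begin{equation}\label{eq:omega}
  17\,\omega_i=1-2\sum_{j(l)=i}\omega_l .
\end{equation}
The sum has at most two terms. So $\omega$ is the fixed point of a
contraction that maps the cube $[0,1/17]^n$ into $[13/17^2,1/17]^n$, and
\begin{equation}\label{eq:size}
  13/17^2\leq\omega_i\leq1/17 .
\end{equation}
Since there are $19$ indices of each parity, (\ref{eq:rel}) gives
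$\langle\omega,[q_1]\rangle=\langle\omega,[q_2]\rangle=1$.

\begin{lem}\label{lem:lattice}
The vectors $[M]$, $M\in\mm$, generate the lattice
$\{v\in\zz^n:\langle\omega,v\rangle\in\zz\}$. If $D=17^{36}$, the numbers
$w_i=D\omega_i$ are integers without a common divisor.
\end{lem}

\begin{proof}
Let $E$ be the lattice generated by all the $[M]$, and $E'$ the one
generated by the $[p_i]$. By the description of the integral relations,
$E/E'$ is the quotient of $\zz^2$ by $(17,2)$ and $(2,17)$, of order
$17^2-2^2$. Hence $\zz^n/E$ has order $D$.

We have $\omega_{38}=1/17$ and $\omega_i=(1-2\omega_{i+1})/17$ for
$3\leq i\leq37$. So the denominator of $\omega_3$ is exactly $17^{36}$.
The image of the homomorphism
$\langle\omega,\cdot\rangle\colon\zz^n/E\to\qq/\zz$ thus has at least $D$
elements. The homomorphism is therefore injective, with image
$D^{-1}\zz/\zz$. Finally, $w_{38}$ is a power of $17$ and $w_3$ is prime
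to $17$.
\end{proof}

We use these weights $w_i$. All the monomials in $\mm$ have degree $D$.
The next lemma says that they are responsible for every coincidence of
degrees below $D$.

\begin{lem}\label{lem:pairs}
Let $m\neq m'$ be monomials of the same degree, less than $D$. Then
$m/m'=M/M'$, where $M$ and $M'$ belong to one triple $\mm_i$.
\end{lem}

\begin{proof}
For $v\in\zz^n$ put $\|v\|=\sum\omega_i|v_i|$. The vector $v=[m]-[m']$
satisfies $\langle\omega,v\rangle=0$ and $\|v\|<2$. By
Lemma~\ref{lem:lattice} there are integers $k_i,K_1,K_2$ with
\[
  v=\sum_ik_i[p_i]+K_1[q_1]+K_2[q_2],\qquad\sum_ik_i+K_1+K_2=0 .
\]
In coordinates, $v_i=17k_i+2k_{j(i)}+K_{c(i)}$.

The function $\tau\mapsto\sum_{i\text{ odd}}\omega_i|k_i+\tau|$ attains
its minimum on $\rr$ at an integer. Using (\ref{eq:rel}) we can add the
same integer to all the $k_i$ with $i$ odd, so we may assume that the
minimum is attained at $\tau=0$. We do the same for the even indices.
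Then $\sum\omega_i|17k_i+K_{c(i)}|\geq17\sum\omega_i|k_i|$, and
(\ref{eq:omega}) and (\ref{eq:size}) give
\begin{equation}\label{eq:dom}
  \|v\|\geq\sum_i\omega_i\bigl(17|k_i|-2|k_{j(i)}|\bigr)
  =\sum_i|k_i|\Bigl(1-4\sum_{j(l)=i}\omega_l\Bigr)
  \geq\frac9{17}\sum_i|k_i| .
\end{equation}
As $4\cdot9/17>2$, it follows that $\sum|k_i|\leq3$.

Let $v'=\sum k_i[p_i]$. By the triangle inequality, the lower bound in
(\ref{eq:dom}) also holds for $\|v'\|$. Each $p_i$ involves at most one
variable of each parity, except that $p_2$ involves two odd ones. So the
support of $v'$ contains at most four indices of each parity. On this
support $|v_i|\geq|v'_i|-|K_{c(i)}|$, and off it $|v_i|=|K_{c(i)}|$. The
$\omega_i$ of each parity add up to $1$, whence
\[
  2>\|v\|\geq\|v'\|+\Bigl(1-\frac8{17}\Bigr)\bigl(|K_1|+|K_2|\bigr)
  \geq\frac9{17}\Bigl(\sum_i|k_i|+|K_1|+|K_2|\Bigr).
\]
The last bracket is therefore at most $3$. It is not zero, and it is even
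because the coefficients add up to zero. So it equals $2$, and
$v=[M]-[M']$ with $M,M'\in\mm$. If $M$ and $M'$ had no variable in
common, we would have $\|v\|=2$.
\end{proof}

The greatest common divisor of two distinct monomials of $\mm$ is a
product of at most four variables, counted with repetition. Hence $M/M'$
is never of the form $x_i/x_l$, and the weights $w_i$ are pairwise
distinct.

\begin{lem}\label{lem:triples}
There are at most three monomials in each degree less than $D$. If there
are three, they are the monomials $m\,M/x_i$, $M\in\mm_i$, for some index
$i$ and some monomial $m$.
\end{lem}

\begin{proof}
Let $m_1,m_2,m_3$ be distinct monomials of the same degree, less than
$D$. Write each of $[m_1]-[m_2]$, $[m_2]-[m_3]$ and $[m_3]-[m_1]$ in the
form $[M]-[M']$. Their sum is a relation with at most six non-zero
coefficients, so it is the trivial relation. This means that there are
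distinct $M_1,M_2,M_3\in\mm$ and a Laurent monomial $L$ such that either
$m_k=L/M_k$ for all $k$, or $m_k=LM_k$ for all $k$.

In the first case $L$ is a common multiple of the $M_k$. The greatest
common divisor of any two of them has degree at most $4D/17$. So
$\deg L\geq(3-12/17)D>2D$ and $\deg m_k>D$, a contradiction.

In the second case $\deg L<0$, so some variable $x_i$ has a negative
exponent in $L$. Then $x_i$ divides all three $M_k$, and
$\{M_1,M_2,M_3\}=\mm_i$. This determines $i$. As $x_i$ has exponent $1$
in $q_{c(i)}$, we conclude that $L=m/x_i$ for a monomial $m$.

Suppose that $m_4$ is a fourth monomial of the same degree, and apply the
above to $m_1,m_2,m_4$. The expression $m_1/m_2=M_1/M_2$ is unique, since
two such expressions differ by a relation with at most four non-zero
coefficients. So we obtain the same $L$, hence the same $i$, and
$m_4=m_3$. This is a contradiction.
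\end{proof}

We now choose the coefficients. As in the Horn--Kapranov parametrisation
of a discriminant (\cite{Kap91}), we prescribe the values of the terms at
the critical point. For $\alpha\in[0,\pi/2]$ put
\[
  \zeta=e^{\ii\alpha},\qquad
  \xi=17\zeta+2\bar\zeta=19\cos\alpha+15\ii\sin\alpha,
\]
and define numbers $z_M$, $M\in\mm$, by
\[
  z_{p_i}=\zeta\quad(i\text{ odd}),\qquad
  z_{p_i}=\bar\zeta\quad(i\text{ even}),\qquad
  z_{q_1}=-\xi,\qquad z_{q_2}=-\bar\xi .
\]
We call a pair $(f,b)$ \emph{adapted} if $f=\sum_{M\in\mm}c_MM$ has real
coefficients, $b\in(\cc^*)^n$, and there is an $\alpha\in(0,\pi/2)$ with
$c_MM(b)=z_M$ for all $M$.

\begin{lem}\label{lem:exists}
Adapted pairs exist.
\end{lem}

\begin{proof}
Define $\theta\in\rr^n$ by
\[
  \langle\theta,[p_1]\rangle=\alpha-\pi,\qquad
  \langle\theta,[p_2]\rangle=\pi-\alpha,\qquad
  \langle\theta,[p_i]\rangle=(-1)^{i+1}\alpha\quad(i\geq3),
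\]
and put $b_i=e^{\ii\theta_i}$. By (\ref{eq:rel}),
\[
  \langle\theta,[q_1]\rangle=-\langle\theta,[q_2]\rangle=(19\alpha-\pi)/15 .
\]
As $\alpha$ goes from $0$ to $\pi/2$, this number goes from $-\pi/15$ to
$17\pi/30$, while $\arg\xi$ goes from $0$ to $\pi/2$. So the two agree
for some $\alpha\in(0,\pi/2)$. For this value $q_1(b)=\xi/|\xi|$ and
$q_2(b)=\bar\xi/|\xi|$, and we can take
\[
  f=-p_1-p_2+p_3+\dots+p_{38}-|\xi|\,(q_1+q_2).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:adapted}
If $(f,b)$ is adapted, then $b$ is an imaginary node of $f$ and condition
$(*)$ holds.
\end{prop}

\begin{proof}
We have $b_i\partial_if(b)=17z_{p_i}+2z_{p_{j(i)}}+z_{q_{c(i)}}=0$, so
$b$ is a critical point.

In the coordinates $\log x_i$ the Hessian at $b$ is
$\sum z_M[M]\otimes[M]$. A vector $v$ is in its kernel if and only if
\begin{equation}\label{eq:kernel}
  \sum_Mz_M\langle v,[M]\rangle\,[M]=0 .
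\end{equation}
This relation must be a combination of the two in (\ref{eq:rel}), so
$\langle v,[p_i]\rangle$ depends only on the parity of $i$. The vector
$\omega$ is in the kernel. After subtracting a multiple of it, we may
assume that $\langle v,[p_i]\rangle$ is $0$ for even $i$ and some $\tau$
for odd $i$. Then (\ref{eq:rel}) gives
$\langle v,[q_1]\rangle=17\tau/15$, and the first coordinate of
(\ref{eq:kernel}) reads
\[
  0=17\zeta\tau-\frac{17}{15}\,\xi\tau=-\frac{68}{15}\,\tau\cos\alpha .
\]
Hence $\tau=0$ and $v=0$. The Hessian thus has rank $n-1$.

The number $\zeta^2$ is not real, and so neither are
$\xi/\zeta=17+2\bar\zeta^2$ and $\xi/\bar\zeta=17\zeta^2+2$. Since the
$c_M$ are real,
\begin{equation}\label{eq:nonreal}
  M(b)/M'(b)\notin\rr\quad
  \text{for any two distinct monomials $M,M'$ of a triple $\mm_i$.}
\end{equation}
In particular the $\cc^*$-invariant function $p_1/p_2$ takes different
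values at $b$ and $\bar b$. So $b$ is an imaginary node.

To prove $(*)$, fix $d<D$ and regard evaluation at $b$ as an $\rr$-linear
map $\rr[x]_d\to\cc$. No monomial vanishes at $b$. By
Lemma~\ref{lem:pairs} and (\ref{eq:nonreal}), the values of two distinct
monomials of degree $d$ are independent over $\rr$. So the map is
injective if there are at most two such monomials. Otherwise there are
three, by Lemma~\ref{lem:triples}, and the kernel is a line. In the
notation of that lemma, this line contains the non-zero polynomial
$m\,\partial_if$, which belongs to $J_f$.
\end{proof}

\section{The series of isolated singularities and its real forms}
\label{sec:series}

Fix an adapted pair $(f,b)$. Let $B$ be the closure of $\cc^*\cdot b$ and
put $\Sigma=B\cup\bar B$. The polynomial $f$ has further critical points
outside the torus. We first remove them by adding terms of higher degree.

\begin{lem}\label{lem:bertini}
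There is a real polynomial $f_0$ with principal part $f$ whose critical
locus near $0$ is $\Sigma$, and whose restriction to $x_1=0$ has an
isolated critical point at $0$.
\end{lem}

\begin{proof}
The ideal of $\Sigma$ has real homogeneous generators $\gamma_l$. For any
constants $a_l$, the polynomial $f_a=f+\sum a_l\gamma_l^{D+1}$ has
principal part $f$ and is critical along $\Sigma$. Off $\Sigma$ some
$\gamma_l$ does not vanish, so $(x,a)\mapsto f_a(x)$ is a submersion
there. By generic smoothness, for $a$ in a non-empty Zariski open set,
$f_a$ has no critical point on $f_a^{-1}(0)\setminus\Sigma$. The same
argument applies in the hyperplane $x_1=0$, which meets $\Sigma$ only at
the origin. We choose a real $a$ in both open sets. This suffices,
because a holomorphic function vanishing at $0$ vanishes on its critical
locus near $0$.
\end{proof}

Put $g_N=f_0+x_1^N$. For large $N$ it has principal part $f$. The formula
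for the Milnor number below is the L\^e--Iomdin formula (\cite{Iom74},
\cite{Le80}), whose short proof in this case we include.

\begin{lem}\label{lem:iomdin}
There is a constant $c_0$ such that, for large $N$, the germ $g_N$ has an
isolated singularity and
\[
  \mu(g_N)=c_0+2(N-1)w_1,\qquad\nu(g_N)=Nw_1 .
\]
\end{lem}

\begin{proof}
Let $\Gamma$ be the germ defined by
$\partial_2f_0=\dots=\partial_nf_0=0$. It meets $x_1=0$ only at the
origin, so it is a complete intersection curve. The number $\mu(g_N)$ is
the intersection number of $\Gamma$ with
$\partial_1g_N=\partial_1f_0+Nx_1^{N-1}$.

For small $s$ the function $f_0^s|_H$ has a non-degenerate critical point
at $b$. Hence $B$ and $\bar B$ occur in $\Gamma$ with multiplicity one.
The map $s\mapsto s\cdot b$ is injective, so it is the normalisation of
$B$, and each of the two branches contributes $(N-1)w_1$. On the other
branches of $\Gamma$ the function $\partial_1f_0$ does not vanish
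identically. For large $N$ their total contribution is therefore a finite
number $c_0$ independent of $N$.

Finally, $x_1^N$ is constant on $H$. So $y(s)=b$ and
$u_{g_N}(s)=b_1^Ns^{Nw_1}$.
\end{proof}

Proposition~\ref{prop:bound} now bounds $\mur(g_N)$ independently of $N$.
It remains to see that a change of real form makes no difference.

\begin{prop}\label{prop:forms}
For all sufficiently large $N$ the following holds. Any real form of
$g_N$ is right equivalent over $\rr$ to a germ $g'$ with principal part
$f'$, where $(f',b')$ is an adapted pair, and $\nu(g')=Nw_1$ with respect
to $b'$.
\end{prop}

\begin{proof}
Transporting complex conjugation by the equivalence with $g_N$, we obtain
an antilinear ring involution $h\mapsto h^*$ of $\oo$ that fixes $g_N$.
It preserves $\mx$ and $J_{g_N}$. Up to equivalence over $\rr$, the real
form is the expression of $g_N$ in any system of coordinates fixed by the
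involution. We have to choose these coordinates well.

Put $w=\min w_i$ and
\[
  o(h)=\ord_{s=0}h(s\cdot b),\qquad o^*(h)=o(h^*).
\]
Both functions are additive on products, satisfy the ultrametric
inequality and vanish on non-zero constants. The minimum of $o$ on $\mx$
is $w$, and on $J_{g_N}$ it is $(N-1)w_1$. The same is then true of
$o^*$. It follows that $o^*\geq(N-1)w$ on $J_{f_0}$, and that
$\min_io^*(x_i)=w$. Let this last minimum be attained at $i=l$.

For $i\neq l$ put $\beta=b_i^{w_l}/b_l^{w_i}$. The polynomial
\[
  \chi_{il}=(x_i^{w_l}-\beta x_l^{w_i})(x_i^{w_l}-\bar\beta x_l^{w_i})
\]
vanishes on $\Sigma$. By the Nullstellensatz there is an $e$, depending
only on $f_0$, such that $\chi_{il}^e\in J_{f_0}$ for all $i\neq l$. So
$o^*(\chi_{il})\geq(N-1)w/e$. On the other hand, if
$w_lo^*(x_i)\neq w_io^*(x_l)$, then $o^*(\chi_{il})\leq2w_iw$. Hence, as
soon as $N>2e\max w_i+1$, the numbers $o^*(x_i)$ are proportional to the
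$w_i$. Comparing the minima, we get $o(x_i^*)=w_i$ for all $i$.

The weights are pairwise distinct, and by (\ref{eq:size}) every monomial
in $\mx^2$ has degree greater than all of them. Therefore
\[
  x_i^*=\varepsilon_ix_i+(\text{terms of higher degree}),\qquad\varepsilon_i\neq0 .
\]
Choose $a_i\in\{1,\ii\}$ with $\delta_i=a_i+\bar a_i\varepsilon_i\neq0$.
The functions
\[
  x_i'=a_ix_i+(a_ix_i)^*=\delta_ix_i+(\text{terms of higher degree})
\]
are coordinates fixed by the involution. In them $g_N$ becomes a real
germ $g'$ with principal part
$f'(x')=f(x_1'/\delta_1,\dots,x_n'/\delta_n)$. In particular $f'$ is
real. Its terms take the values $z_M$ at
$b'=(\delta_1b_1,\dots,\delta_nb_n)$, so $(f',b')$ is adapted.

After a change of parameter, the arc $s\cdot b$ is given in the new
coordinates by $s\cdot y_0(s)$, where $y_0(0)=b'$ and $y_0(s)$ lies in
the hyperplane $x_1'=b_1'$. Along this arc $g'$ has order $Nw_1$, and its
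partial derivatives have order at least $(N-1)w_1$. So the gradient of
$(g')^s$ at $y_0(s)$ is $O(s^k)$, with $k=(N-1)w_1-D$. By non-degeneracy,
the critical point $y(s)$ of $(g')^s$ on the hyperplane satisfies
$y(s)-y_0(s)=O(s^k)$. Hence
\[
  u_{g'}(s)=g'(s\cdot y_0(s))+O(s^{D+2k}).
\]
For large $N$ we have $D+2k>Nw_1$, and so $\nu(g')=Nw_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first statement is Lemma~\ref{lem:iomdin}. Let $N$ be large and let
$g'$ be a real form of $g_N$, taken as in Proposition~\ref{prop:forms}.
By Propositions~\ref{prop:adapted} and~\ref{prop:bound},
\[
  \mur(g')\leq c_0+2(N-1)w_1-2Nw_1+2D-2=c_0-2w_1+2D-2 .
\]
We take the right hand side as $C$.

Let now $n>38$. By the real splitting lemma, a real form of
$g_N+x_{39}^2+\dots+x_n^2$ is equivalent over $\rr$ to
$g'(x_1,\dots,x_{38})\pm x_{39}^2\pm\dots\pm x_n^2$ for some real germ
$g'$. Stably equivalent complex germs in the same number of variables are
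right equivalent (\cite{AGV85}, \S11), so $g'$ is a real form of $g_N$.
Adding the squares to a versal deformation of $g'$ gives a versal
deformation with the same critical points, so the bound is unchanged.
\end{proof}

For large $N$ we have $\mu(g_N)>C$. This answers the questions of Arnold
and Vassiliev, and gives the following stronger statement.

\begin{cor}
For $n\geq38$ there is no function $\Phi$ with $\Phi(\mu)\to\infty$ as
$\mu\to\infty$ such that every real isolated singularity in $n$ variables
with Milnor number $\mu$ has a real form $g$ with $\mur(g)\geq\Phi(\mu)$.
\end{cor}

\begin{rem}
The theorem also separates real from complex adjacencies. For small
$t\neq0$ the function $f_0+(x_1-t)^N$ has singularities of type $A_{N-1}$
at the points of $\Sigma\cap\{x_1=t\}$. On the other hand, if a real
deformation of a real form of $g_N$ splits off a \emph{real} point of
type $A_k$, then $k\leq C$. Indeed, by adding a small real polynomial of
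degree at most $k$ one can split such a point into $k$ non-degenerate
real ones.
\end{rem}

\begin{rem}
The exponent $17$, and with it the dimension $38=2(17+2)$, was chosen to
keep the proof of Lemma~\ref{lem:pairs} short. We have not determined the
least number of variables in which Theorem~\ref{thm:main} holds. By
\cite{Por26} it is at least three.
\end{rem}

\end{document}
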